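\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\Ea{{\mathcal E}}
\def\Ma{{\mathcal M}}
\def\Oa{{\mathcal O}}
\def\Ra{{\mathcal R}}
\def\Xa{{\mathcal X}}
\def\Fr{{\mathfrak F}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}

\title{K\"ahler monodromy and finite presentation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mirror symmetry predicts that the fundamental group of the complement of the principal $A$-determinant acts on the derived category of a toric Calabi--Yau variety. We construct this action for a series of smooth examples and show that it is not faithful. Its image need not be finitely presented, so no other algebraic parameter space can remove the kernel. The same obstruction occurs for a projective Calabi--Yau threefold.
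\end{abstract}

\maketitle

\section{Introduction.}

This note concerns the question of whether the K\"ahler monodromy action on the derived category of a smooth toric Calabi--Yau variety is faithful. We answer it in the negative. The obstruction lies in the group of autoequivalences itself, and it does not depend on the model chosen for the K\"ahler moduli space.

\medskip

According to homological mirror symmetry, the fundamental group of the K\"ahler parameter space $\Ma$ of a Calabi--Yau variety $X$ should act on $D^b(X).$ Loops near the large radius limit should act by tensoring with line bundles. Kontsevich proposed that a distinguished loop around the principal component of the discriminant acts by the spherical twist along the structure sheaf (see \cite{Ho}, \cite{ST}). When $X$ is the total space of the canonical bundle of a Fano variety $Y,$ the relevant sheaf is the structure sheaf of the zero section. In both cases we write
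$$\Gamma(X) \subset \Aut D^b(X)$$
for the subgroup generated by this twist and by $\Pic X.$

For toric $X,$ the space $\Ma$ is the complement of the principal $A$-determinant of Gelfand, Kapranov and Zelevinsky \cite{GKZ}, taken modulo a torus. Donovan and Segal \cite{DS} obtained faithful actions for the deformations of resolved surface singularities of type $A.$ They also pointed out that the physical picture leaves the question of faithfulness undecided.

\medskip

Let $X_n$ be the total space of the canonical bundle of the $n$-th power of the Hirzebruch surface $F_1.$ It is a smooth toric Calabi--Yau variety of dimension $2n+1.$ Our principal result is the following.

\medskip

{\bf Theorem \ref{thm:main}.}
{\it Over $\CC,$ and for $n \geq 124,$ no finitely presented subgroup of $\Aut D^b(X_n)$ contains $\Gamma(X_n).$}

\medskip

Fundamental groups of complex algebraic varieties and orbifolds are finitely presented. Hence none of them can act faithfully on $D^b(X_n)$ in the predicted way. In Theorem \ref{thm:action} we construct the predicted action of $\pi_1(\Ma)$ for all $n$ and in all characteristics, and we show that its image is $\Gamma(X_n).$ This leads to the following statement.

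\medskip

{\bf Corollary \ref{cor:kernel}.}
{\it Over $\CC,$ the monodromy action on $D^b(X_n)$ is not faithful for $n \geq 6.$ For $n \geq 124,$ its kernel is not the normal closure of a finite set, and the action is unfaithful in every characteristic.}

\medskip

The proof exhibits, for each prime $p,$ two twists in $\Gamma(X_n)$ which commute in every characteristic except $p.$ A finite presentation would survive reduction modulo almost all primes, so it cannot exist. If the variety has moduli, then divisors in the moduli space can play the role of the primes, and we obtain an example in dimension three.

\medskip

{\bf Theorem \ref{thm:schoen}.}
{\it Let $X$ be a very general Schoen threefold. No finitely presented subgroup of $\Aut D^b(X)$ contains $\Gamma(X).$ In particular, $\Aut D^b(X)$ is not finitely presented.}

\medskip

These results contrast with the faithfulness theorems of Seidel--Thomas \cite{ST} and Donovan--Segal \cite{DS}, of Hirano--Wemyss \cite{HW} for threefold flops, and of Bayer--Bridgeland \cite{BB} for K3 surfaces of Picard rank one. The toric action was constructed by Halpern-Leistner and Sam \cite{HS} in the quasi-symmetric case, which does not include $X_n,$ and in further examples by Kite \cite{Ki}. \v{S}penko and Van den Bergh \cite{SV} constructed it on the toric boundary. A recent account is given in \cite{BHH}.

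\medskip

We have made no attempt to minimize $n,$ and our arguments do not decide faithfulness for toric threefolds.

\section{Review of spherical twists and parameter spaces}

\subsection{Spherical twists}
All ground fields are algebraically closed. Let $X$ be a smooth quasi-projective variety over a field $k,$ of dimension $d \geq 2,$ with trivial canonical bundle. Consider the kernels in $D^b(X \times X)$ whose support is proper over both factors. We denote by $\Aut D^b(X)$ the group of isomorphism classes of such kernels that are invertible under convolution.

A kernel which fixes all skyscraper sheaves is a line bundle on the diagonal (cf. \cite[Corollary 5.23]{Hu}). Thus a kernel inducing the identity functor is $\Oa_\Delta,$ and relations in $\Aut D^b(X)$ can be checked on functors. For projective $X,$ this group contains all exact $k$-linear autoequivalences, by Orlov's theorem \cite[Theorem 5.14]{Hu}.

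An object $S$ with proper support is {\it spherical} if $\Hom^*(S,S)=k \oplus k[-d].$ Its twist
$$T_S(F)= {\rm Cone}\big(\Hom^*(S,F)\otimes S \to F\big)$$
belongs to $\Aut D^b(X).$ We have $T_{S[1]}=T_S,$ $T_S(S)\cong S[1-d]$ and $T_{\Phi(S)}=\Phi T_S \Phi^{-1}$ for any $\Phi\in\Aut D^b(X)$ (see \cite{ST} and \cite[Chapter 8]{Hu}). The next lemma is an easy case of the commutation criteria in \cite{Ke}, \cite{BK}.

\begin{lemma}\label{lem:comm}
Let $S,S'$ be spherical objects. Assume that some $P \in D^b(X)$ satisfies $\Hom^*(P,S)\neq 0$ and $\Hom^*(P,S')=0.$ Then $T_S$ and $T_{S'}$ commute if and only if $\Hom^*(S,S')=0.$
\end{lemma}

\begin{proof}
Put $G=T_S(S').$ If $\Hom^*(S,S')=0,$ then $G\cong S'$ and the twists commute. Conversely, if they commute, then $T_{S'}(G)\cong G[1-d].$ Since $\Hom^*(P,S')=0,$ we get
$$\Hom^*(P,G)\cong\Hom^*(P,T_{S'}(G))\cong\Hom^*(P,G)[1-d].$$
This graded space is finite dimensional, so it vanishes. But it is isomorphic to $\Hom^*(S,S')\otimes \Hom^*(P,S)[1].$
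\end{proof}

\subsection{Mutations}
Let $Y$ be a smooth projective variety, $X$ the total space of $K_Y,$ and $i: Y \to X$ the zero section. We identify $\Pic X$ with $\Pic Y.$ For $E,F \in D^b(Y),$ we have
\begin{equation}\label{eq:hom}
\Hom^*_X(i_*E,i_*F)\cong \Hom^*_Y(E,F)\oplus \Hom^*_Y(F,E)^\vee[-d].
\end{equation}
In particular, $i_*E$ is spherical when $E$ is exceptional. We abbreviate $T_{i_*E}$ to $T_E.$

Let $(E,F)$ be an exceptional pair, so that $\Hom^*(F,E)=0.$ Its left mutation is $({\bf L}_EF,E),$ where ${\bf L}_EF$ is the cone of $\Hom^*(E,F)\otimes E \to F.$ The inverse operation is the right mutation. Formula (\ref{eq:hom}) gives
\begin{equation}\label{eq:mut}
T_E(i_*F)\cong i_*{\bf L}_EF, \qquad T_{{\bf L}_EF}=T_ET_FT_E^{-1}.
\end{equation}

We consider exceptional collections up to shifts of their members. Mutations define an action of the braid group on them. For a full collection $(E_1,\ldots,E_\mu),$ moving $E_1$ to the last place by right mutations turns it into $E_1\otimes K_Y^{-1}$ \cite{Bo}.

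The functor $i_*$ is spherical. Its twist is $-\otimes K_Y,$ and its cotwist is a shift of the Serre functor. For such a functor, a semiorthogonal decomposition of the source factors the twist into the twists of the components (\cite[Section 3]{AA}, \cite[Theorem 4.14]{HLS}). For a full exceptional collection, this means that
\begin{equation}\label{eq:prod}
T_{E_1}\cdots T_{E_\mu}= -\otimes K_Y.
\end{equation}

\subsection{The parameter space}\label{sec:par}
Write $F_1$ as the blow-up of $\PP^2$ at a point, with exceptional curve $C$ and hyperplane class $H.$ From now on, $Y=F_1^n.$ The set $A$ associated to $X_n$ consists of the origin and the ray generators of the fan of $Y,$ placed at height one. All proper faces of ${\rm conv}(A)$ are unimodular simplices. By \cite[Theorem 10.1.2]{GKZ}, the principal $A$-determinant $E_A$ is the product of the discriminant $\Delta_A$ and positive powers of the vertex coefficients. The parameter space is
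$$\Ma=\big(\CC^A\setminus\{E_A=0\}\big)/(\CC^\times)^{2n+1}.$$

After rescaling the variables, a Laurent polynomial supported on $A$ with non-zero vertex coefficients takes the form $w-t,$ where $t\in\CC$ and
$$w=\sum_{j=1}^n \Big(x_j+y_j+q_j\frac{y_j}{x_j}+\frac{q_j'}{y_j}\Big).$$
Let $Q=(\CC^\times)^{2n}$ be the torus with coordinates $q_j,q_j'.$ Let $U\subset \CC\times Q$ be the set where $t$ is not a critical value of $w.$ Then $\Ma=U/\CC^\times,$ where $\CC^\times$ acts freely, with weights $1,1,2$ on $t,q_j,q'_j.$

We identify $\pi_1(Q)$ with $\Pic Y.$ Along the loop of class $L,$ the winding numbers of $q_j$ and $q_j'$ are the degrees of $L$ on the curve classes $C$ and $H-C$ of the $j$-th factor. Taking $t$ to be large and positive gives a continuous section of $U\to Q,$ and hence the {\it large radius loops} $\ell_L \in \pi_1(\Ma).$

For positive $q_j,q_j',$ the function $w$ has a unique critical point with positive coordinates. The {\it conifold loop} $m$ approaches the corresponding critical value from the right and encircles it counterclockwise. Loops are composed from left to right.

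\section{Torsion and relations among twists}

We begin with the obstruction to finite presentation. It is a geometric form of the fact that all marked groups close to a finitely presented one are quotients of it (see \cite{CG}).

Let $B$ be an integral noetherian scheme, and let $\Xa\to B$ be a smooth quasi-projective family of Calabi--Yau varieties. Fix finitely many perfect complexes on $\Xa\times_B\Xa$ which restrict to elements of $\Aut D^b(\Xa_b)$ at each geometric point $b.$ They define homomorphisms
$$\phi_b:\Fr\to \Aut D^b(\Xa_b)$$
from one finitely generated free group $\Fr.$ Let $\eta:\Spec \CC\to B$ lie over the generic point.

\begin{proposition}\label{prop:spec}
Assume that every non-empty open subset of $B$ has a geometric point $b$ with $\ker\phi_\eta\not\subset\ker\phi_b.$ Then no finitely presented subgroup of $\Aut D^b(\Xa_\eta)$ contains $\phi_\eta(\Fr).$
\end{proposition}

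\begin{proof}
Suppose that $G$ is such a subgroup. Choose kernels for a finite set of generators of $G$ and for their inverses. Finitely many isomorphisms between convolutions express that these kernels are mutually inverse, that they satisfy the defining relations of $G,$ and that the images of the generators of $\Fr$ are given words in them.

We may assume that $B=\Spec R$ with $R\subset\CC.$ The field $\CC$ is the filtered union of its finitely generated $R$-subalgebras. The chosen kernels, the conditions on their supports, and the finitely many isomorphisms therefore descend to one such subalgebra $R'$ \cite[Proposition 3.20]{TT}.

Convolution commutes with base change, because $\Xa$ is flat over $B.$ Hence each geometric point $b$ of $\Spec R'$ gives a homomorphism $G\to\Aut D^b(\Xa_b)$ whose composition with $\phi_\eta$ is $\phi_b.$ It follows that $\ker\phi_\eta\subset\ker\phi_b.$ By Chevalley's theorem, all geometric points of some non-empty open subset of $B$ lift to $\Spec R'.$ This contradicts the assumption.
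\end{proof}

We will apply this with $B=\Spec\ZZ$ and the standard model of $X_n$ over $\ZZ.$ Let $\Fr$ be the free group on the symbols $m$ and $\ell_L,$ with $L$ in a basis of $\Pic Y.$ Over a field $k,$ put $\phi_k(m)=T_{\Oa_Y}$ and $\phi_k(\ell_L)=-\otimes L.$ In the rest of this section, complexes on $Y$ are perfect and defined over $\ZZ.$ Conditions on their morphisms are required to hold over every field.

\begin{definition}
An exact triangle $F\to G\to E$ is {\it elementary} if $E$ is exceptional and $\Hom^*(E,G)=\Hom^*(F,E)=0.$ Let $\Ra$ be the smallest class of complexes which contains all line bundles, is closed under shifts and isomorphisms, and has the following property. If the term $E$ of an elementary triangle lies in $\Ra,$ and one of $F,G$ lies in $\Ra,$ then so does the other.
\end{definition}

\begin{lemma}\label{lem:class}
Every $G\in\Ra$ is exceptional, and there is an element $m_G\in\Fr$ such that $\phi_k(m_G)=T_G$ for all $k.$ Exterior products of members of the classes $\Ra$ on $F_1^{n'}$ and $F_1^{n''}$ belong to the class $\Ra$ on $F_1^{n'+n''}.$
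\end{lemma}

\begin{proof}
The twist of a line bundle is conjugate to $T_{\Oa_Y}$ under $\Pic Y.$ In an elementary triangle, we have
$$\Hom^*(F,F)\cong\Hom^*(F,G)\cong\Hom^*(G,G).$$
Moreover, $\Hom^*(E,F)$ is spanned by the connecting morphism, so $G\cong{\bf L}_EF.$ The first assertion now follows by induction from (\ref{eq:mut}).

The exterior product of an elementary triangle with an exceptional object is elementary. Induction on $G'$ shows that $G'\boxtimes L\in\Ra$ for every line bundle $L.$ Induction on $G''$ then shows that $G'\boxtimes G''\in\Ra.$
\end{proof}

Let $C_j \subset Y$ be the preimage of $C$ under the $j$-th projection. For $V\subset\{1,\ldots,n\},$ put $L_V=\Oa(\sum_{j\in V}C_j).$ On $F_1$ we have $H^*(\Oa(C))=k$ and $H^*(\Oa(-C))=0.$ Therefore
\begin{equation}\label{eq:bool}
\Hom^*(L_V,L_{V'})=\begin{cases} k & \text{if } V\subset V',\\ 0 & \text{otherwise.}\end{cases}
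\end{equation}
The non-zero spaces lie in degree zero and are spanned by the natural inclusions. In particular, morphisms between complexes of sums of the $L_V$ are computed by the naive Hom complex.

We need two families of such complexes. The first one is modeled on the cellular complexes used for monomial ideals \cite{BS}. Write $\{1,\ldots,n\}=W_0\sqcup W,$ and let $Z$ be a simplicial complex with vertex set $W.$ Suppose that its simplices have {\it labels} $\lambda(\sigma)\subset W_0,$ with $\lambda(\emptyset)=\emptyset$ and $\lambda(\sigma)\subset\lambda(\tau)$ for $\sigma\subset\tau.$ Define
$$R_Z=\Big[\ \Oa\to\bigoplus_{|\sigma|=1}L_{\lambda(\sigma)\sqcup\sigma}\to\bigoplus_{|\sigma|=2}L_{\lambda(\sigma)\sqcup\sigma}\to\cdots\Big],$$
where the maps are the natural inclusions with the usual simplicial signs.

\begin{proposition}\label{prop:RZ}
The complex $R_Z$ belongs to $\Ra.$ For $V\subset W_0,$ the Hom complex from $R_Z$ to $L_{V\sqcup W}$ is, up to a fixed shift and naturally in $V,$ the augmented chain complex of
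$$Z_V=\{\sigma\in Z:\lambda(\sigma)\subset V\}.$$
If $W$ is not a simplex of $Z,$ then $\Hom^*(L_{V\sqcup W},R_Z)=0.$
\end{proposition}

\begin{proof}
The last two assertions follow from (\ref{eq:bool}). For the first one, we use induction on the number of simplices, starting from $R_{\{\emptyset\}}=\Oa.$ Let $Z'$ be obtained from $Z$ by removing a maximal simplex $\tau\neq\emptyset,$ and put $L=L_{\lambda(\tau)\sqcup\tau}.$ There is a triangle
$$R_Z\to R_{Z'}\to L[1-|\tau|].$$
No simplex of $Z'$ contains $\tau,$ so $\Hom^*(L,R_{Z'})=0.$ The Hom complex from $R_Z$ to $L$ is the augmented chain complex of the full simplex $\tau,$ which is acyclic. Hence the triangle is elementary.
\end{proof}

The second family lives on $F_1^3.$ Let $V(s),$ $s\in\ZZ,$ be the sequence of period six whose terms for $s=0,\ldots,5$ are
$$\{1\},\quad\{1,2\},\quad\{2\},\quad\{2,3\},\quad\{3\},\quad\{1,3\}.$$
Put $P_s=L_{V(s)}.$ For a finite interval $I\subset\ZZ,$ define the complex
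$$M_I=\Big[\bigoplus_{s\in I\ {\rm even}}P_s\to\bigoplus_{s\in I\ {\rm odd}}P_s\Big]$$
in degrees $-1$ and $0.$ The component $P_s\to P_{s\pm1}$ is the natural inclusion multiplied by $\pm1.$

\begin{proposition}\label{prop:string}
If the endpoints of $I$ have the same parity, then $M_I\in\Ra.$
\end{proposition}

\begin{proof}
Let $s$ be even, let $s'=s\pm1,$ and put $N=M_{\{s,s'\}}.$ The triangle $P_{s'}\to N\to P_s[1]$ is elementary, so $N\in\Ra.$

By (\ref{eq:bool}), the space $\Hom^*(N,P_a)$ vanishes unless $a$ is congruent to $s$ or $2s-s'$ modulo $6.$ The inclusion $P_s\to P_{2s-s'}$ induces an isomorphism between the two remaining spaces. Say that $I$ {\it cuts} a pair of consecutive integers if it contains exactly one element of some translate of that pair by $6\ZZ.$ This argument and its dual show that
\begin{align*}
\Hom^*(N,M_I)&=0 \quad\text{unless $I$ cuts }\{s,2s-s'\},\\
\Hom^*(M_I,N)&=0 \quad\text{unless $I$ cuts }\{s',2s'-s\}.
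\end{align*}

Now let $I=[a,b]$ with $a\equiv b \pmod 2,$ and put $I'=[a,b+2]$ and $N=M_{[b+1,b+2]}.$ The interval $I'$ does not cut $\{b,b+1\},$ and $I$ does not cut $\{b+2,b+3\}.$ Hence the triangle $M_I\to M_{I'}\to N$ is elementary for odd $b,$ and the triangle $M_{I'}\to M_I\to N[1]$ is elementary for even $b.$ The result follows by induction on $b-a.$
\end{proof}

For $r\geq2,$ we obtain a member of $\Ra$ on $F_1^6,$
$$G_r=M_{[0,2r]}\boxtimes M_{[1,2r-3]}.$$
Write $s\preceq s'$ if $s=s',$ or if $s$ is even and $s'=s\pm1.$ We use the product order on $\ZZ^2.$ For a {\it site} $u=(x,y)\in\ZZ^2,$ put $P_u=P_x\boxtimes P_y.$ If $u\preceq u',$ there is a natural inclusion $P_u\to P_{u'}.$

\begin{lemma}\label{lem:rect}
Let $J=[1,2r-1]\times[0,2r-2].$ The space $\Hom^*(P_u,G_r)$ lies in degree zero and has a basis indexed by the sites in $J\cap(u+6\ZZ^2).$ For $u\preceq u'$ and $c\in6\ZZ^2,$ the inclusion $P_u\to P_{u'}$ sends the basis vector at $u'+c$ to the one at $u+c,$ or to zero if $u+c\notin J.$
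\end{lemma}

\begin{proof}
By the K\"unneth formula, we can treat the two factors separately. The Hom complex from $P_x$ to $M_I$ is a direct sum over $s\in x+6\ZZ.$ The summand for $s$ has a generator for each $s'\in I$ with $s\preceq s'.$

For odd $s,$ we get $k$ if $s\in I$ and zero otherwise. For even $s$ in the interior of $I,$ we get the complex $k\to k^2,$ in whose cokernel the generators at $s-1$ and $s+1$ are identified. For an even endpoint of $I,$ the summand is acyclic. For even $s\notin I,$ it is $k$ if $s$ is adjacent to $I$ and zero otherwise. Thus $I=[0,2r]$ gives the range $[1,2r-1],$ and $I=[1,2r-3]$ gives the range $[0,2r-2],$ with the stated maps.
\end{proof}

We now choose $Z.$ Consider the two-dimensional CW complex with one vertex and with the loops and discs listed below, for $i\in\ZZ/3.$ Each loop or disc has a site in $(\ZZ/6)^2,$ equal to $(2i,2i)$ plus the offset in the table. A disc is attached along the word obtained by reading its boundary from left to right.
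$$
\begin{array}{c|c}
\text{loop}&\text{offset}\\ \hline
b_i&(0,0)\\
b_i'&(2,0)\\
a_i&(1,0)\\
a_i'&(2,1)
\end{array}
\qquad\qquad
\begin{array}{c|c|c}
\text{disc}&\text{offset}&\text{boundary}\\ \hline
e_i&(1,0)&b_i'-b_i+a_i\\
e_i'&(2,1)&b_{i+1}-b_i'\\
f_i&(1,1)&a_i'-a_i\\
f_i'&(3,1)&a_{i+1}-a_i'
\end{array}
$$
Let $W_0=\{1,\ldots,6\}.$ Label the vertex by $\emptyset,$ and label a cell with site $u$ by the set $V\subset W_0$ for which $L_V=P_u.$ Every loop in the boundary of a disc has a site $\preceq$ the site of that disc, so the labels are monotone.

Subdivide each loop into three edges. Triangulate each disc using a central vertex and an inner ring with as many vertices as the subdivided boundary. Each simplex inherits the label of the open cell containing its interior. The result is a labeled simplicial complex $Z$ with
$$|W|=1+12\cdot2+3\cdot10+9\cdot7=118,$$
so that $n=124.$

\begin{proposition}\label{prop:tors}
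Let $r\geq2.$ Over a field $k,$ the space $\Hom^*(R_Z,G_r\boxtimes L_W)$ vanishes if and only if $r\neq0$ in $k.$
\end{proposition}

\begin{proof}
Subdivision gives a quasi-isomorphism from the reduced cellular chain complex of $Z_V$ to its augmented simplicial chain complex, naturally in $V.$ We apply Proposition \ref{prop:RZ} to the terms of $G_r$ and use Lemma \ref{lem:rect}. Up to a shift, the space in question is then the homology of the two-term complex
$$\bigoplus_{\rm discs}\Hom(P_u,G_r)\to\bigoplus_{\rm loops}\Hom(P_u,G_r),$$
where $u$ is the site of the cell and the map is given by the table.

A basis of this complex consists of the cells together with lifts of their sites to $J.$ Let $i$ run over $\ZZ,$ and write the lifts as $(2i+6j,2i)$ plus the offset. The complex is a direct sum over $j\in\ZZ.$ For fixed $j,$ arrange the lifted cells in two sequences
$$\ldots,a_i,f_i,a_i',f_i',a_{i+1},\ldots\qquad\text{and}\qquad\ldots,b_i,e_i,b_i',e_i',b_{i+1},\ldots$$
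The first spans a subcomplex, and the second spans the quotient. In each of these, the boundary of a disc is the difference of its two neighbors.

Both coordinates of the site are non-decreasing along each sequence, so the cells over $J$ form a segment. Comparing the offsets with the inequalities $1\leq x\leq2r-1$ and $0\leq y\leq2r-2,$ we find that the non-empty segments have the following ends.
$$
\begin{array}{c|c|c}
&\text{first sequence}&\text{second sequence}\\ \hline
j>0&a,\ldots,f&b,\ldots,e\\
j=0&a_0,\ldots,a_{r-1}&e_0,\ldots,e_{r-1}\\
j<0&f',\ldots,a&e,\ldots,b'
\end{array}
$$
A segment with a loop at one end and a disc at the other is acyclic. Hence only $j=0$ contributes.

For $j=0,$ the homology of the first segment is one-dimensional, spanned by the common class of the $a_i.$ The homology of the second is one-dimensional, spanned by the sum of its discs. The connecting map sends this sum to $a_0+\cdots+a_{r-1},$ so it is multiplication by $r.$
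\end{proof}

\begin{corollary}\label{cor:rel}
For $n\geq124$ and every $r\geq2,$ there is an element $g_r\in\Fr$ such that $\phi_k(g_r)=1$ if and only if $r\neq0$ in $k.$
\end{corollary}

\begin{proof}
Pull back $R=R_Z$ and $G=G_r\boxtimes L_W$ from the first $124$ factors. They lie in $\Ra,$ and we let $g_r$ be the commutator of $m_R$ and $m_G.$ By Proposition \ref{prop:RZ}, we have $\Hom^*(G,R)=0.$ Thus Lemma \ref{lem:comm} applies to $S=i_*G$ and $S'=i_*R,$ with $P$ the pullback of $G$ to $X_n.$ The claim follows from (\ref{eq:hom}) and Proposition \ref{prop:tors}.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Over $\CC,$ and for $n\geq124,$ no finitely presented subgroup of $\Aut D^b(X_n)$ contains $\Gamma(X_n).$
\end{theorem}

\begin{proof}
For every prime $p,$ the element $g_p$ acts trivially over $\CC$ and non-trivially over $\overline{\FF}_p.$ Apply Proposition \ref{prop:spec} with $B=\Spec\ZZ.$
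\end{proof}

\section{Critical values and the monodromy action}

We construct the action of $\pi_1(\Ma)$ by the Zariski--van Kampen method, which was used for other toric examples in \cite{Ki}. The function $w$ has $\mu=4^n$ critical values, counted with multiplicity. Let $Q^\circ\subset Q$ be the set where they are distinct.

At a point where their imaginary parts are distinct, we number them from top to bottom. Let $m_j$ be the loop in the $t$-plane which approaches the $j$-th value horizontally from the right and encircles it counterclockwise. The product $m_1\cdots m_\mu$ is a large counterclockwise circle.

Suppose that two consecutive values exchange heights along a path in $Q^\circ,$ with the descending one passing on the right. Then the new loops are expressed through the old ones by
\begin{equation}\label{eq:hur}
(m_j,m_{j+1})\mapsto(m_jm_{j+1}m_j^{-1},m_j).
\end{equation}
If it passes on the left, the inverse rule applies. We {\it transport} an exceptional collection of length $\mu$ along the path by performing a left mutation in the first case and a right mutation in the second. The result depends only on the braid traced by the critical values. By (\ref{eq:mut}), the twists of the members of the collection obey the same rule (\ref{eq:hur}).

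\medskip

Consider first the case $n=1$ (compare \cite{AKO}). Put $z=q'/q^2.$ The critical points are given by $x=qu,$ $y=qu^2,$ and the critical values are $qv,$ where
\begin{equation}\label{eq:crit}
u^3(u+1)=z,\qquad v=2u^2+3u.
\end{equation}
As in the study of toric walls in \cite{KS}, \cite{HK}, we group the critical values by their leading terms and match the groups with a semiorthogonal decomposition. For small $z,$ three values of $v$ are asymptotic to the branches of $3z^{1/3},$ and the fourth tends to $-1.$ We take the base point $q=e^{i\delta},$ $z=\epsilon,$ with $0<\epsilon^{1/3}\ll\delta\ll1,$ and we attach to it the full exceptional collection
$$\Ea=\big(\Oa(-H),\ \Oa,\ \Oa(H),\ \Oa_C\big).$$
The object $\Oa$ is attached to the rightmost value, whose loop is $m.$

For general $n,$ the critical values are the sums of critical values of the factors. We take a generic base point near the product of the base points above. We let $\Ea$ consist of the exterior products, ordered by the heights of the corresponding sums. This order refines the product order, so $\Ea$ is a full exceptional collection. Again $\Oa_Y$ corresponds to $m.$

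\begin{proposition}\label{prop:transport}
Let $\gamma$ be a loop in $Q^\circ$ whose class in $\pi_1(Q)$ is $L.$ Then the transport of $\Ea$ along $\gamma$ is $\Ea\otimes L.$
\end{proposition}

\begin{proof}
Let $n=1.$ With $u=s-3/4$ and $z_0=-27/256,$ the equations (\ref{eq:crit}) become
\begin{equation}\label{eq:s}
z-z_0=s^4-2s^3+\tfrac98s^2,\qquad v=2s^2-\tfrac98.
\end{equation}
Two distinct roots with the same $v$ would be $s$ and $-s,$ and the first equation rules this out. A multiple root with $z\neq0$ occurs only for $z=z_0.$ Thus $Q^\circ=\CC^\times\times(\CC^\times\setminus\{z_0\})$ in the coordinates $(q,z).$ Transport commutes with tensoring by line bundles, so it is enough to check three generators of $\pi_1(Q^\circ).$

The loop of $q$ with $z$ fixed has class $K_Y^{-1}.$ Its braid is the full counterclockwise twist. This moves the first object to the last place four times by right mutations, and gives $\Ea\otimes K_Y^{-1}.$

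The small loop of $z$ around $0$ has class $\Oa(H).$ The fourth value stays at the bottom, and the other three rotate by $2\pi/3.$ The top one descends on the left of the other two. The result is
$$\big(\Oa,\ \Oa(H),\ \Oa(2H),\ \Oa_C\big)=\Ea\otimes\Oa(H).$$

For the loop around $z_0,$ we first move $(\arg q,\arg z)$ linearly from $(\delta,0)$ to $(\pi/2-\delta,-\pi).$ The argument of the second value stays between $0$ and $\pi/6,$ and the fourth value stays at the bottom. Hence the order does not change.

Next we move $z$ along the real axis towards $z_0.$ There are two real values $v_3<0$ and $v_4<-1,$ and a conjugate pair $v_1,v_2.$ The sum of the four is $-1,$ so the conjugate pair has positive real part, also at $z_0.$ Its arguments tend to $\pm\pi/3$ as $z\to0.$ Since the four values remain distinct, their order after multiplication by $q=ie^{-i\delta}$ is constant, provided $\delta$ is small.

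Near $z_0,$ formula (\ref{eq:s}) shows that $v_3-v_4$ is asymptotic to a non-zero multiple of $(z-z_0)^{3/2}.$ The loop therefore performs three right mutations of the last pair:
$$(\Oa(H),\Oa_C)\mapsto(\Oa_C,\Oa(H-C))\mapsto(\Oa(H-C),\Oa(H))\mapsto(\Oa(H),\Oa_C).$$
It fixes $\Ea,$ as required.

\medskip

For general $n,$ it suffices to show that transport commutes with exterior products. This is a categorical form of Gabrielov's description of distinguished bases for sums of functions \cite{Ga}. Consider all $n$-tuples of four-point configurations $\{v^j_1,\ldots,v^j_4\}\subset\CC$ whose $4^n$ sums are distinct. We may perturb our path in this larger space, so that it crosses the walls
$$\sum_j {\rm Im}\,\big(v^j_{\alpha_j}-v^j_{\beta_j}\big)=0$$
transversally and one at a time. At such a crossing, the sums of equal height form disjoint pairs. They are indexed by the pairs of multi-indices which agree with $\alpha$ and $\beta$ at the places where $\alpha_j\neq\beta_j,$ and with each other elsewhere.

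If $\alpha$ and $\beta$ differ at only one place, then two values cross in that factor. The mutations of the product collection are the exterior products of the mutation in that factor with fixed exceptional objects.

If they differ at several places, then no crossing occurs in any factor, and the non-zero terms in the displayed sum have both signs. The two objects of each pair are then orthogonal in both directions, by the K\"unneth formula. Their mutation is a transposition.

In both cases, the mutated collection is the product of the transported collections, in the new order.
\end{proof}

\begin{theorem}\label{thm:action}
For every $n\geq 1$ and every field $k,$ there is a homomorphism $\rho_k:\pi_1(\Ma)\to\Aut D^b(X_n)$ with $\rho_k(\ell_L)=-\otimes L$ and $\rho_k(m)=T_{\Oa_Y}.$ Its image is $\Gamma(X_n).$
\end{theorem}

\begin{proof}
The preimage $U^\circ$ of $Q^\circ$ in $U$ is a fiber bundle over $Q^\circ$ with a section. Its fundamental group is the semidirect product of $\pi_1(Q^\circ)$ with the free group on $m_1,\ldots,m_\mu.$ For a loop $\gamma$ in the section, the elements $\gamma m_j\gamma^{-1}$ are obtained by applying the rule (\ref{eq:hur}) along $\gamma.$

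Write $\Ea=(E_1,\ldots,E_\mu).$ Send $m_j$ to $T_{E_j},$ and send a loop in $Q^\circ$ of class $L$ to $-\otimes L.$ By Proposition \ref{prop:transport}, this defines a homomorphism on $\pi_1(U^\circ).$

The group $\pi_1(U)$ is obtained by killing small loops around the components of the hypersurface $U\setminus U^\circ.$ These components are the preimages of the components of $Q\setminus Q^\circ,$ so the loops can be chosen in the section. They are contractible in $Q,$ and therefore act trivially.

Finally, $\pi_1(\Ma)$ is the quotient of $\pi_1(U)$ by the class $m_1\cdots m_\mu\,\ell_{K_Y}^{-1}$ of a $\CC^\times$-orbit. This class acts trivially by (\ref{eq:prod}), and we obtain $\rho_k.$

The triangle $\Oa\to\Oa_C\to\Oa(-C)[1]$ on $F_1$ is elementary. By Lemma \ref{lem:class}, all the $E_j$ lie in $\Ra$ and their twists lie in $\Gamma(X_n).$ This determines the image.
\end{proof}

\section{Applications}

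\begin{example}\label{ex:rp2}
Let $Z$ be the triangulation of $\RR\PP^2$ with six vertices, with all labels empty, and let $n\geq6.$ By Proposition \ref{prop:RZ}, we have $\Hom^*(L_W,R_Z)=0,$ while $\Hom^*(R_Z,L_W)$ is the reduced homology of $\RR\PP^2$ with coefficients in $k.$ Let $g\in\Fr$ be the commutator of $m_{R_Z}$ and $m_{L_W}.$ As in Corollary \ref{cor:rel}, we find that $\phi_k(g)=1$ if and only if the characteristic of $k$ is not $2.$
\end{example}

\begin{corollary}\label{cor:kernel}
The action $\rho_\CC$ is not faithful for $n\geq6.$ For $n\geq124,$ its kernel is not the normal closure of a finite set, and $\rho_k$ is unfaithful for every $k.$
\end{corollary}

\begin{proof}
Each $\phi_k$ is the composition of $\rho_k$ with the natural map $\Fr\to\pi_1(\Ma),$ which does not depend on $k.$ The element $g$ of Example \ref{ex:rp2} is non-trivial in $\pi_1(\Ma),$ because it acts non-trivially in characteristic $2.$ It lies in the kernel of $\rho_\CC.$ In the same way, for $n \geq 124,$ the element $g_p$ is a non-trivial element of the kernel of $\rho_k$ whenever $p$ is a prime invertible in $k.$

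The group $\pi_1(\Ma)$ is finitely presented. If the kernel of $\rho_\CC$ were the normal closure of a finite set, then $\Gamma(X_n)$ would be finitely presented. This is excluded by Theorem \ref{thm:main}.
\end{proof}

\begin{example}
For $j=1,2,$ let $\varpi_j:\Sigma_j\to\PP^1$ be a complex rational elliptic surface with twelve nodal fibers and a zero section $o_j.$ Let $B\subset{\rm PGL}_2$ be the open set of those $h$ for which $\varpi_1$ and $h\varpi_2$ have no common critical value. For $h\in B,$ the fiber product $\Xa_h$ of these two maps is a smooth projective threefold, with trivial canonical bundle and $H^1(\Oa)=H^2(\Oa)=0.$ These varieties were introduced by Schoen \cite{Sc}.
\end{example}

\begin{theorem}\label{thm:schoen}
For very general $h,$ no finitely presented subgroup of $\Aut D^b(\Xa_h)$ contains $\Gamma(\Xa_h).$ In particular, $\Aut D^b(\Xa_h)$ is not finitely presented.
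\end{theorem}

\begin{proof}
Choose sections $\sigma_j\neq o_j.$ The height formula \cite{Sh} shows that they have infinite order and that
$$(r\sigma_j)\cdot o_j=r^2(1+\sigma_j\cdot o_j)-1,\qquad r\geq1,$$
where $r\sigma_j$ is the multiple in the Mordell--Weil group. Let $\Theta_{j,r}\subset\PP^1$ be the finite set over which $r\sigma_j$ meets $o_j.$

Multiplication by a positive integer is \'etale along the zero section. Hence, over a fixed point of $\PP^1,$ the local intersection number of $r\sigma_j$ and $o_j$ is bounded independently of $r.$ The total intersection number is unbounded, so $\bigcup_r\Theta_{j,r}$ is infinite.

Put $N_j=\Oa(\sigma_j-o_j),$ and let $L$ be the restriction of $N_1\boxtimes N_2$ to $\Xa_h.$ A line bundle of degree zero on an integral curve of arithmetic genus one has no cohomology unless it is trivial. Therefore the support of $R\varpi_{j*}N_j^r$ is exactly $\Theta_{j,r}.$ By flat base change and the projection formula,
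$$H^*(\Xa_h,L^r)=H^*\big(\PP^1,\ R\varpi_{1*}N_1^r\otimes^{\bf L}h_*R\varpi_{2*}N_2^r\big).$$
This vanishes if and only if $\Theta_{1,r}\cap h(\Theta_{2,r})=\emptyset.$

Apply Lemma \ref{lem:comm} to $S=\Oa$ and $S'=L^r,$ with $P$ the derived dual of the structure sheaf of a general fiber of $\Xa_h\to\PP^1.$ We find that $T_\Oa$ commutes with its conjugate by $-\otimes L^r$ if and only if $\Theta_{1,r}\cap h(\Theta_{2,r})=\emptyset.$

Regard $B$ as a variety over a countable algebraically closed subfield of $\CC$ over which the surfaces and sections are defined. A very general $h$ lies over its generic point, and there all these commutation relations hold.

Now let $t_1\in\Theta_{1,r}$ and $t_2\in\Theta_{2,r'}.$ The relation with exponent $rr'$ fails on the hypersurface $h(t_2)=t_1.$ There are infinitely many distinct irreducible hypersurfaces of this form in ${\rm PGL}_2,$ so their union meets every non-empty open subset of $B.$ Proposition \ref{prop:spec}, applied to the kernels of $T_\Oa$ and $-\otimes L,$ completes the proof.
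\end{proof}

\section{Final comments and some questions}

In both examples, the relations that we found hold on the general member of a family and fail on some special member. This suggests that faithfulness should be asked of the whole family. For $X_n,$ the question is whether the kernels of all the $\rho_k$ have trivial intersection. The commutator of $g_2$ and $g_3$ acts trivially over every field, and we do not know whether it is trivial in $\pi_1(\Ma).$

\medskip

It would also be interesting to find the smallest dimension in which the action on a smooth toric Calabi--Yau variety has a kernel. Corollary \ref{cor:kernel} gives the upper bound $13.$ The mirror of a toric threefold is governed by a curve, and it seems possible that the torsion used here cannot occur in that case.

\begin{thebibliography}{AKO}

\bibitem[AA]{AA} N. Addington, P. S. Aspinwall, {\it Categories of massless D-branes and del Pezzo surfaces}, arXiv:1305.5767.

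\bibitem[AKO]{AKO} D. Auroux, L. Katzarkov, D. Orlov, {\it Mirror symmetry for weighted projective planes and their noncommutative deformations}, Ann. of Math. 167 (2008).

\bibitem[BK]{BK} F. Barbacovi, K. Kikuta, {\it Spherical twists, relations and the center of autoequivalence groups of K3 surfaces}, arXiv:2210.00228.

\bibitem[BHH]{BHH} M. Barbieri, A. Hanlon, J. Hicks, {\it Monodromy action of mirror stops for toric Calabi--Yau surfaces}, arXiv:2604.27615.

\bibitem[BB]{BB} A. Bayer, T. Bridgeland, {\it Derived automorphism groups of K3 surfaces of Picard rank 1}, Duke Math. J. 166 (2017).

\bibitem[BS]{BS} D. Bayer, B. Sturmfels, {\it Cellular resolutions of monomial modules}, J. Reine Angew. Math. 502 (1998).

\bibitem[Bo]{Bo} A. Bondal, {\it Representations of associative algebras and coherent sheaves}, Math. USSR Izv. 34 (1990).

\bibitem[CG]{CG} C. Champetier, V. Guirardel, {\it Limit groups as limits of free groups}, Israel J. Math. 146 (2005).

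\bibitem[DS]{DS} W. Donovan, E. Segal, {\it Mixed braid group actions from deformations of surface singularities}, Comm. Math. Phys. 335 (2015).

\bibitem[Ga]{Ga} A. Gabrielov, {\it Intersection matrices for certain singularities}, Funct. Anal. Appl. 7 (1973).

\bibitem[GKZ]{GKZ} I. Gelfand, M. Kapranov, A. Zelevinsky, {\it Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem[HS]{HS} D. Halpern-Leistner, S. Sam, {\it Combinatorial constructions of derived equivalences}, J. Amer. Math. Soc. 33 (2020).

\bibitem[HLS]{HLS} D. Halpern-Leistner, I. Shipman, {\it Autoequivalences of derived categories via geometric invariant theory}, Adv. Math. 303 (2016).

\bibitem[HW]{HW} Y. Hirano, M. Wemyss, {\it Faithful actions from hyperplane arrangements}, Geom. Topol. 22 (2018).

\bibitem[Ho]{Ho} R. P. Horja, {\it Hypergeometric functions and mirror symmetry in toric varieties}, arXiv:math/9912109.

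\bibitem[HK]{HK} R. P. Horja, L. Katzarkov, {\it Discriminants and toric $K$--theory}, arXiv:2205.00903.

\bibitem[Hu]{Hu} D. Huybrechts, {\it Fourier--Mukai transforms in algebraic geometry}, Oxford University Press, 2006.

\bibitem[Ke]{Ke} A. Keating, {\it Dehn twists and free subgroups of symplectic mapping class groups}, J. Topol. 7 (2014).

\bibitem[Ki]{Ki} A. Kite, {\it Fundamental group actions on derived categories}, Ph.D. thesis, King's College London, 2018.

\bibitem[KS]{KS} A. Kite, E. Segal, {\it Discriminants and semi-orthogonal decompositions}, arXiv:2102.08412.

\bibitem[Sc]{Sc} C. Schoen, {\it On fiber products of rational elliptic surfaces with section}, Math. Z. 197 (1988).

\bibitem[ST]{ST} P. Seidel, R. Thomas, {\it Braid group actions on derived categories of coherent sheaves}, Duke Math. J. 108 (2001).

\bibitem[Sh]{Sh} T. Shioda, {\it On the Mordell--Weil lattices}, Comment. Math. Univ. St. Pauli 39 (1990).

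\bibitem[SV]{SV} \v{S}. \v{S}penko, M. Van den Bergh, {\it HMS symmetries of toric boundary divisors}, arXiv:2403.15660.

\bibitem[TT]{TT} R. Thomason, T. Trobaugh, {\it Higher algebraic $K$-theory of schemes and of derived categories}, The Grothendieck Festschrift III, Birkh\"auser, 1990.

\end{thebibliography}

\end{document}
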